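\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\def\Remarks{\noindent\textbf{Remarks.}\ }
\let\Re\relax \let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\Ul}{U_{\rm lin}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\tz}{\tilde\zeta}

\title[nonlinear wave attractors]{Formation and period doubling of nonlinear internal wave attractors}
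\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nonlinear Boussinesq equations in a two-dimensional tank with Morse--Smale ray dynamics, driven by a time-periodic force of amplitude $\eps$. We prove that the wave attractor of linear theory forms and is stable in the energy norm up to any fixed multiple of the time $\eps^{-1/3}$. This holds with no-slip walls, uniformly for small viscosity. The time scale is sharp: at a large multiple of $\eps^{-1/3}$, an arbitrarily small relative perturbation of the force produces a wave of half the frequency which carries a fixed fraction of the energy. The mechanism is the parametric subharmonic instability seen in experiments.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the effect of nonlinearity on internal wave attractors. We show that attractors form in the full Boussinesq system, we determine the time scale on which they are stable, and we exhibit the instability that ends this regime.

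Attractors were predicted by Maas and Lam \cite{ML} and observed in \cite{MBSL}. Their mathematical study started with models given by $0$th order pseudodifferential operators, in the work of Colin de Verdi\`ere and Saint-Raymond \cite{CS} and of Dyatlov and Zworski \cite{DZ}. Wang \cite{W} developed the scattering theory of these models. Dyatlov, Wang and Zworski \cite{DWZ} treated tanks with boundary. Viscosity was included by Galkowski and Zworski \cite{GZ} for the models, and by J\'ez\'equel and Wang \cite{JW} for the stationary problem in analytic tanks. All these results are linear. In the laboratory, strongly forced attractors break up through resonant subharmonic waves, as found by Scolan, Ermanyuk and Dauxois \cite{SED}; see also \cite{BEJSD,JO}. To our knowledge, neither the formation nor the instability of an attractor has been proved for the nonlinear equations.

\subsection{Main results}

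Let $\Omega\subset\RR^2$ be a bounded simply connected domain with smooth boundary, and let $\ee=(0,1)$. Fix $\lambda\in(0,1)$ and $F\in C^\infty(\overline\Omega;\RR^2)$. The velocity $u$ and the buoyancy perturbation $\rho$ of a uniformly stratified fluid satisfy
\begin{equation}\label{bous}
\begin{split}
\partial_tu+u\cdot\nabla u+\nabla\pi&=\rho\ee+\nu\Delta u+\eps F\cos\lambda t+G_u,\qquad \operatorname{div}u=0,\\
\partial_t\rho+u\cdot\nabla\rho&=-u\cdot\ee+\nu\Delta\rho+G_\rho .
\end{split}
\end{equation}
Here $G=(G_u,G_\rho)$ is a perturbation of the force. We put $U=(u,\rho)$ and write $\|\cdot\|$ for the $L^2$ norm.

If $\nu>0$ we impose $U|_{\partial\Omega}=0$, and \emph{solution} means the Leray solution, which is global and unique. If $\nu=0$ we require $u$ to be tangent to $\partial\Omega$, and \emph{solution} means any weak solution that is weakly continuous in $L^2$ and satisfies the energy inequality. This includes all classical solutions.

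Let $\Ul$ solve the linearization of \eqref{bous} at $U=0$, with $\eps=1$, $\nu=0$, $G=0$ and $\Ul(0)=0$. This is the linear attractor. We call $F$ \emph{resonant} if $\|\Ul(t)\|^2$ is not $o(t)$ as $t\to\infty$. This is the generic case, see \S\ref{examples}. For resonant $F$ the norm $\|\eps\Ul(t)\|$ is comparable to $\eps t^{1/2}$, and all errors below should be compared with this quantity.

\begin{theo}\label{t1}
Suppose $\Omega$ and $\lambda$ satisfy the assumptions in \S\ref{assumption}. There is $C$ such that for $0<\eps\le1$, $T\ge1$ and $0\le\nu\le T^{-3}$, every solution of \eqref{bous} satisfies
\[
\sup_{0\le t\le T}\|U(t)-\eps\Ul(t)\|\le Ce^{C\eps T^3}\Big(\eps+\eps(\nu T^5)^{\frac14}+\|U(0)\|+\int_0^T\|G\|\,dt\Big).
\]
\end{theo}

For a fluid starting from rest with $G=0$, and for $T=K\eps^{-1/3}$ with $K$ fixed, the relative error tends to zero whenever $\nu=o(\eps)$. If $\nu\le\eps^{5/3}$ the error is $O(\eps)$, which is the size of the bounded remainder in the linear asymptotics of \cite{DWZ}.

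Let $T_0=2\pi/\lambda$. The linear flow is unitary and the force is $T_0$-periodic, so
\begin{equation}\label{periodic}
\|\Ul(t)-\Ul(t-T_0)\|=\|\Ul(T_0)\|,\qquad t\ge T_0 .
\end{equation}
Thus the attractor has the period of the force, up to a bounded error. Our second result shows that the period can double.

\begin{theo}\label{t2}
Suppose $\Omega$ and $\lambda$ satisfy the assumptions in \S\ref{assumption} and $F$ is resonant. There is $c_0>0$ with the following property. For every $\eta>0$ there are $K_0,\eps_0>0$ such that, for $0<\eps<\eps_0$ and $0\le\nu\le\eps^{5/3}$, one can find $T\in[\eps^{-1/3},K_0\eps^{-1/3}]$ and a smooth $G$ with
\[
\int_0^T\|G\|\,dt\le\eta\,\eps T^{\frac12},
\]
for which the solution of \eqref{bous} with $U(0)=0$ is smooth on $[0,T]$ and
\[
\|U(T)-U(T-T_0)\|\ge c_0\,\eps T^{\frac12},\qquad \|U(T)-U(T-2T_0)\|\le\eta\,\eps T^{\frac12}.
\]
\end{theo}

The essential point is that $c_0$ does not depend on $\eta$. The new wave lies within distance $O(\eps^{1/3})$ of one side of the attractor. Its wavelength is of order $\eps^{2/3}$, and its frequency in the frame moving with the fluid is $\lambda/2$.

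Given times $T_\eps$ and viscosities $\nu_\eps\le\eps^{5/3}$, we say that the attractor is \emph{stable up to time $T_\eps$} if for every $\eta'>0$ there is $\eta>0$ such that, for small $\eps$ and all $T\in[\eta^{-1},T_\eps]$,
\[
\|U(0)\|+\int_0^T\|G\|\,dt\le\eta\eps T^{\frac12}\quad\Longrightarrow\quad\sup_{[0,T]}\|U-\eps\Ul\|\le\eta'\eps T^{\frac12}.
\]

\begin{corr}\label{cor}
Under the assumptions of Theorem \ref{t2}:
\begin{enumerate}
\item The attractor is stable up to time $T_\eps$ if and only if $T_\eps=O(\eps^{-1/3})$.
\item There is $c>0$ such that for $0<\eps\le c$, $0<\nu\le c\eps$ and $G=0$, the average of $\|U\|^2$ over any time interval of length $2\eps^{-1/3}$ is at least $c\eps^{5/3}$, for every solution.
\end{enumerate}
\end{corr}

The exponents have a simple explanation. At time $t$ the attractor has width $1/t$, velocity $\eps t$ and strain $\eps t^2$. The strain accumulates to order one when $\eps t^3\sim1$. A wave of wave number $k$ has group velocity of order $1/k$, so it stays in the attractor for a time $k/t$. It is amplified if this exceeds $(\eps t^2)^{-1}$, that is, if $k\gtrsim\eps^{-2/3}$. It survives viscosity if $\nu k^2\lesssim\eps t^2$, that is, if $\nu\lesssim\eps^{5/3}$.

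The parametric subharmonic instability is classical in fluid mechanics, see the review \cite{DJOV}. Karimi and Akylas \cite{KA} formally derived amplitude equations for fine-scale subharmonics on a beam. Rigorous results are due to Bianchini, Maspero and Pasquali \cite{BMP} on spectral instability and to Bianchini, Franzoi and Maspero \cite{BFM} on nonlinear instability. These works start from a prescribed primary wave. Here the primary wave is built up by the force and the walls, and is neither periodic in space nor stationary. We also have to follow the subharmonic until it acts back on the attractor.

Several other ideas are borrowed. Our description of outgoing waves by log-periodic data on the limit cycles follows \cite{CS,W}. The gluing in Lemma \ref{cohom} is a smooth version of the complex torus of Buff and Goncharuk \cite{BG}. The nonlinear cancellation in a beam goes back to Tabaei and Akylas \cite{TA}. We handle the no-slip condition with Kato's corrector \cite{K}; compare \cite{VY}. Expanding around a growing mode, as in \S\ref{amp}, is in the spirit of Grenier \cite{Gr}.

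\smallskip
\Remarks 1. Theorem \ref{t2} perturbs the force, in the norm in which Theorem \ref{t1} gives stability. We do not prove that the solution with $G=0$ and $U(0)=0$ breaks up at this time.

\noindent 2. Part (2) of Corollary \ref{cor} holds at all times, including after any breakdown. Its lower bound is much larger than the energy $\eps^2$ of a bounded linear response.

\subsection{Assumptions on $\Omega$ and $\lambda$}\label{assumption}

For $\mu\in(0,1)$ put $\ell^\pm(x,\mu)=\pm x_1/\sqrt{1-\mu^2}+x_2/\mu$. We assume the Morse--Smale conditions of \cite{DWZ}, where the two coordinates are interchanged.
\begin{enumerate}
\item Each of $\ell^\pm(\cdot,\lambda)|_{\partial\Omega}$ has exactly two critical points, and they are nondegenerate.
\end{enumerate}
There are then smooth orientation reversing involutions $\gamma^\pm$ of $\partial\Omega$ with $\ell^\pm\circ\gamma^\pm=\ell^\pm$. The chess billiard is $b=\gamma^+\circ\gamma^-$.
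\begin{enumerate}\setcounter{enumi}{1}
\item The map $b$ has periodic points, and all of them are hyperbolic.
\end{enumerate}
The segments joining the periodic points $o$ to $\gamma^\pm(o)$ are the \emph{chords} $\Gamma_l$. They form finitely many closed polygonal rays, whose union we denote by $\Gamma$.

\subsection{Examples}\label{examples}

Tilted squares and trapezia with rounded corners satisfy these assumptions on intervals of frequencies \cite[\S2]{DWZ}. A force $F$ is resonant as soon as its circulation around one closed ray is nonzero (Lemma \ref{profile}). Resonance therefore holds outside a hyperplane of forces.

\subsection{Organization of this paper}

In \S\ref{out} we construct outgoing stationary solutions that depend smoothly on the frequency. In \S\ref{lin} we superpose them to get sharp pointwise bounds for the linear attractor, and its profile. Theorem \ref{t1} is proved in \S\ref{stab}. In \S\ref{amp} we solve the amplitude equations of the instability. In \S\ref{sub} we prove Theorem \ref{t2} and Corollary \ref{cor}.

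\section{Outgoing solutions}\label{out}

We write $u=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi)$ and $\curl u=\partial_2u_1-\partial_1u_2$. Let $\Pi$ be the orthogonal projection onto the pairs $(u,\rho)$ with $u$ divergence free and tangent to $\partial\Omega$. On its range, $\mathcal LU=\Pi(\rho\ee,-u\cdot\ee)$ is bounded and skew-adjoint. The field $e^{i\mu t}(\nabla^\perp\psi,\partial_1\psi/(i\mu))$ solves $(\partial_t-\mathcal L)U=e^{i\mu t}\Pi(F,0)$ if
\begin{equation}\label{stat}
(\partial_1^2-\mu^2\Delta)\psi=i\mu\curl F,\qquad\psi|_{\partial\Omega}=0 .
\end{equation}
Outgoing solutions of this problem were obtained in \cite{DWZ} by limiting absorption. We need their exact form, jointly in $x$ and $\mu$, so we construct them directly. In this section $\mu$ ranges over a small interval $J\ni\lambda$.

\subsection{Coordinates}

We use the following facts from \cite[\S\S2.1--2.2]{DWZ}. The assumptions are open in $\mu$. The periodic points of $b$ are finite in number, have a common minimal period $n$, and depend smoothly on $\mu$. They are not critical points of $\ell^\pm$. The involutions $\gamma^\pm$ conjugate $b$ to $b^{-1}$. Finally, $\partial_\mu b$ never vanishes.

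Put $B=b^n$, and list its fixed points $o_j$ in cyclic order. They are alternately sinks and sources. Let $\kappa_j=B'(o_j)$ and $\vartheta_j=2\pi/|\log\kappa_j|$, and let $I_j$ be the open arc from $o_j$ to $o_{j+1}$. Since $\partial_\mu o_j=\partial_\mu B/(1-\kappa_j)$, sinks and sources move in opposite directions, with nonzero speed.

By Sternberg's theorem \cite{S}, there is a coordinate $y_j$ on $I_{j-1}\cup\{o_j\}\cup I_j$ with $y_j\circ B=\kappa_jy_j$, unique up to a constant factor. It can be chosen smooth in $\mu$: at a sink it is $\lim\kappa_j^{-N}(B^N-o_j)$, and the convergence holds with all derivatives. We fix its sign by requiring $\partial_\mu y_j<0$ at $o_j$. The orientations of the $y_j$ then alternate. Therefore $y_j$ and $y_{j+1}$ have the same sign on $I_j$, and
\begin{equation}\label{posmult}
\gamma^\pm(o_j)=o_{j'}\quad\Longrightarrow\quad y_{j'}\circ\gamma^\pm\ \text{is a positive multiple of}\ y_j .
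\end{equation}

Suppose the chord $\Gamma_l$ joins $o_j$ to $\gamma^\pm(o_j)$. Near $\Gamma_l$, let $Y_l(x,\mu)$ be the function of $\ell^\pm(x,\mu)$ and $\mu$ which equals $y_j$ on $\partial\Omega$ near $o_j$. We write $\vartheta_l$ for $\vartheta_j$. The derivative $\partial_\mu Y_l$ is affine along $\Gamma_l$, and it is negative at both endpoints by \eqref{posmult}. Hence
\begin{equation}\label{mono}
\partial_\mu Y_l<0\quad\text{near }\Gamma_l .
\end{equation}
The equation $Y_l(x,\mu_l(x))=0$ thus defines a smooth function $\mu_l$ near $\Gamma_l$. It equals $\lambda$ on $\Gamma_l$, and $\nabla\mu_l\ne0$.

We fix cutoffs $\chi_l$, equal to $1$ near $\Gamma_l$ and supported in thin neighborhoods of $\Gamma_l$. We take them so thin that parallel chords have disjoint cutoffs, and that each chord contains a segment away from the other cutoffs. We then shrink $J$.

\subsection{A cohomological equation}

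A distributional $1$-form on $\partial\Omega$ is called \emph{outgoing} if it is smooth away from the $o_j$, and near each $o_j$ it is the sum of a smooth form and
\begin{equation}\label{omegaj}
\varpi_j=\Big(\int_0^\infty e^{i\xi y_j}\alpha_j(\vartheta_j\log\xi)\,d\xi\Big)dy_j,\qquad\alpha_j\in C^\infty(\RR/2\pi\ZZ).
\end{equation}
A family of such forms is \emph{smooth} if the $\alpha_j$ and the smooth parts are smooth in $\mu$. Note that $B^*\varpi_j=\varpi_j$. By \eqref{posmult}, pullback by $\gamma^\pm$ preserves smooth outgoing families.

\begin{lemm}\label{cohom}
For $f\in C^\infty(J\times\partial\Omega)$, after shrinking $J$, there is a smooth family of outgoing forms with $B^*\varpi-\varpi=df$.
\end{lemm}

\begin{proof}
\textbf{Step 1. Reduction.} On $I_{j-1}\cup\{o_j\}\cup I_j$ the equation has a smooth solution $\varpi_j^0$. It is $-\sum_{N\ge0}(B^N)^*df$ at a sink and $\sum_{N\ge1}(B^{-N})^*df$ at a source.

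Let $C_j$ be the circle $I_j/B$, oriented in the direction in which $B$ moves points. The forms $\varpi_j^0+\varpi_j$ patch together if and only if
\begin{equation}\label{jump}
\varpi_j-\varpi_{j+1}=r_j:=\varpi_{j+1}^0-\varpi_j^0\quad\text{on }C_j\text{ for all }j .
\end{equation}
We have $\int_y^{B(y)}\varpi_j^0=f(y)-f(o_j)$, since both sides have the same differential and vanish at $o_j$. Hence $\sum_j\int_{C_j}r_j=0$.

The function $\theta_j=\vartheta_j\log|y_j|$ identifies both $C_{j-1}$ and $C_j$ with $\RR/2\pi\ZZ$. Write $\alpha_j(s)=\sum_k\alpha_{jk}e^{-iks}$. With $\boldsymbol\Gamma$ denoting Euler's function,
\[
\int_0^\infty e^{i\xi y}\xi^{-ik\vartheta}d\xi=i\boldsymbol\Gamma(1-ik\vartheta)e^{\pi k\vartheta/2}(y+i0)^{-1+ik\vartheta}.
\]
It follows that
\begin{equation}\label{trace}
\varpi_j=\sum_k\frac{c_{jk}\,e^{ik\theta_j}}{1+e^{\mp\pi k\vartheta_j}}\,d\theta_j\quad\text{on }\pm y_j>0,
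\end{equation}
where $c_{jk}=2i\vartheta_j^{-1}\boldsymbol\Gamma(1-ik\vartheta_j)\cosh(\pi k\vartheta_j/2)\alpha_{jk}$. This multiplier and its inverse are polynomially bounded in $k$, together with their $\mu$-derivatives. We may therefore take the smooth functions $c_j=\sum_kc_{jk}e^{ik\theta_j}$ as unknowns, and write \eqref{jump} as $\mathcal Tc=r$.

\noindent\textbf{Step 2. A parametrix.} Let $\Pi_+$ and $\Pi_-$ be the projections onto the modes $k\ge0$ and $k<0$. Modulo smoothing operators, the right side of \eqref{trace} is $(\Pi_\pm c_j)d\theta_j$. If $\pm y_j>0$ on $I_j$, define
\[
(\mathcal Qr)_j=\Pi_\pm(r_j/d\theta_j)-\Pi_\mp(r_{j-1}/d\theta_j).
\]
The coordinates $\theta_j$ and $\theta_{j+1}$ have opposite orientations on $C_j$. The pseudodifferential operator $\Pi_\pm$ in one of them is therefore $\Pi_\mp$ in the other, modulo smoothing. Hence $\mathcal T\mathcal Q=I+R_\mu$, where $R_\mu$ has a smooth kernel depending smoothly on $\mu$. In particular the range of $\mathcal T$ is closed, and its annihilator consists of smooth functions.

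\noindent\textbf{Step 3. The cokernel.} Suppose $u_j\in C^\infty(C_j)$ annihilate the range. Then $\int_{C_j}u_j\varpi_j=\int_{C_{j-1}}u_{j-1}\varpi_j$ for every $c_j$. Let $u^\pm$ be the one of $u_{j-1},u_j$ which lives on $\pm y_j>0$, and expand it in $\theta_j$. By \eqref{trace}, $\hat u^-(k)=e^{-\pi k\vartheta_j}\hat u^+(k)$. Thus
\begin{equation}\label{flux}
\sum_kk|\hat u^+(k)|^2-\sum_kk|\hat u^-(k)|^2=\sum_kk(1-e^{-2\pi k\vartheta_j})|\hat u^+(k)|^2\ge0 .
\end{equation}
Up to a factor $\pm2\pi$, the left side is $\mathcal E_j-\mathcal E_{j-1}$, where $\mathcal E_j=\Im\int_{C_j}\bar u_j\,du_j$. When we pass from $j$ to $j+1$, the labels $\pm$ are interchanged, and the orientation of $\theta_j$ relative to $B$ is reversed. The sign of the factor is therefore the same for all $j$.

Summing over $j$ gives equality in \eqref{flux}, so all the $u_j$ equal one constant. Constants do annihilate the range, so the range is $\{r:\sum_j\int_{C_j}r_j=0\}$.

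Fix $r^0$ with $\sum_j\int_{C_j}r^0_j=1$. The map $\widetilde{\mathcal T}(c,a)=\mathcal Tc+ar^0$ is onto, and $I+R_\lambda$ has index zero. We can thus add to $(\mathcal Q,0)$ a smoothing operator of finite rank to get $\widetilde{\mathcal Q}$ such that $\widetilde{\mathcal T}\widetilde{\mathcal Q}$ is invertible at $\mu=\lambda$. This operator is the identity plus a smooth family of smoothing operators, and so is its inverse for $\mu$ near $\lambda$. We obtain a smooth family with $\mathcal Tc+ar^0=r$. Integration shows that $a=0$.
\end{proof}

\begin{prop}\label{outgoing}
For $\mu\in J$ there are solutions $\psi_\mu$ of \eqref{stat}, and functions $\alpha_l\in C^\infty(J\times\RR/2\pi\ZZ)$, such that
\begin{equation}\label{psimu}
\psi_\mu(x)-\sum_l\chi_l(x)\int_0^\infty e^{i\xi Y_l(x,\mu)}\alpha_l\big(\mu,\vartheta_l(\mu)\log\xi\big)\chi_0(\xi)\frac{d\xi}{\xi}\ \in\ C^\infty(J\times\overline\Omega).
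\end{equation}
Here $\chi_0$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$.
\end{prop}

\begin{proof}
The operator in \eqref{stat} is a multiple of $\partial_{\ell^+}\partial_{\ell^-}$. Extending $F$ and integrating twice gives a solution $\psi^0\in C^\infty(J\times\overline\Omega)$ of the equation without the boundary condition. Put $f_0=\psi^0|_{\partial\Omega}$, and define affine involutions on outgoing families by
\[
\mathcal I_+\varpi=(\gamma^+)^*\varpi,\qquad\mathcal I_-\varpi=(\gamma^-)^*(\varpi+df_0)-df_0 .
\]
Then $(\mathcal I_-\mathcal I_+)^n\varpi=B^*\varpi-df$ for some smooth $f$. By Lemma \ref{cohom} this map has fixed points. On the affine space of its fixed points, $\mathcal I_\pm$ generate a finite dihedral group. Averaging over this group gives $\varpi$ fixed by both $\mathcal I_+$ and $\mathcal I_-$.

The forms $\varpi^+=\varpi$ and $\varpi^-=-\varpi-df_0$ are invariant under $\gamma^+$ and $\gamma^-$ respectively. Hence $\varpi^\pm=d(H_\pm\circ\ell^\pm)$ on $\partial\Omega$ for some functions $H_\pm$. These are smooth up to the critical values of $\ell^\pm$, by Whitney's theorem on even functions. The function $\psi^0+H_+(\ell^+)+H_-(\ell^-)$ solves the equation and is constant on $\partial\Omega$. We subtract this constant. Integrating \eqref{omegaj} gives \eqref{psimu}.
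\end{proof}

\section{The linear attractor}\label{lin}

Take $\varphi\in C_c^\infty(J)$ equal to $1$ near $\lambda$, and define
\[
\mathcal K(s)=\frac1{2\pi}\int e^{i\mu s}\varphi(\mu)\Big(\nabla^\perp\psi_\mu,\frac{\partial_1\psi_\mu}{i\mu}\Big)d\mu,\qquad V(t)=\int_{-\infty}^te^{i\lambda(t-s)}\mathcal K(s)\,ds .
\]
Let $S^r$ be the class of smooth functions $p(x,s)$ on $\overline\Omega\times\RR$ which vanish for $s\le1$ and satisfy $|\partial_x^\beta\partial_s^jp|\le C_{\beta j}s^{r-j}(\log2s)^{|\beta|}$.

\begin{lemm}\label{free}
Modulo a Schwartz function of $s$ with values in $C^\infty(\overline\Omega)$,
\[
\mathcal K(s)=\sum_le^{i\mu_l(x)s}\mathbf a_l(x,s),
\]
where $\mathbf a_l\in S^0$ is supported over $\supp\chi_l$. For $s\ge2$,
\begin{equation}\label{symbol}
\mathbf a_l=i\tilde\alpha_l\Big(\nabla^\perp\mu_l,\frac{\partial_1\mu_l}{i\mu_l}\Big)\ \bmod S^{-3/4},
\end{equation}
where $\tilde\alpha_l=\chi_l\varphi(\mu_l)\,\alpha_l\big(\mu_l,\vartheta_l(\mu_l)\log(s/|\partial_\mu Y_l(x,\mu_l)|)\big)$.
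\end{lemm}

\begin{proof}
Insert \eqref{psimu}. The smooth part gives a Schwartz function. The other terms have phase $\mu s+\xi Y_l$. By \eqref{mono}, its $\mu$-derivative is comparable to $|s|+\xi$ unless $s$ is positive and comparable to $\xi$. Integration by parts in $\mu$ removes the rest of the region, and shows that $\mathcal K(s)$ is smooth.

Now put $\xi=s\xi'$. The phase $\mu+\xi'Y_l$ has one critical point, $\mu=\mu_l(x)$, $\xi'=|\partial_\mu Y_l|^{-1}$. Its Hessian has determinant $-(\partial_\mu Y_l)^2$ and signature $0$. Each $\mu$-derivative of the amplitude costs at most a factor $\log s$. By stationary phase \cite[\S7.7]{H}, the stream function is $e^{i\mu_ls}s^{-1}\tilde\alpha_l$ up to an amplitude in $S^{-7/4}$. The same holds with the extra factor $1/(i\mu)$. Differentiation gives \eqref{symbol}.
\end{proof}

Put $\omega_l=\mu_l-\lambda$ and $\mathcal J_l[p]=\int_0^te^{i\omega_ls}p\,ds$. Then
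\begin{equation}\label{Vdec}
V=\sum_lV_l+R,\qquad V_l=e^{i\lambda t}\mathcal J_l[\mathbf a_l].
\end{equation}
Here $R$ is bounded in $C^\infty(\overline\Omega)$, and the $t$-derivatives of $e^{-i\lambda t}R$ decay rapidly. We set
\[
Z=(Z_u,Z_\rho)=\Re V,\qquad\fm(t,x)=\langle t\rangle\big\langle t\dist(x,\Gamma)\big\rangle^{-1}.
\]
Note that $1\lesssim\fm\le\langle t\rangle$ and $\|\fm\|\lesssim\langle t\rangle^{1/2}$.

\begin{prop}\label{bounds}
The field $Z$ is smooth, and its stream function vanishes on $\partial\Omega$. For $t\ge0$,
\begin{gather}
\|(\partial_t-\mathcal L)Z-\Pi(F,0)\cos\lambda t\|\lesssim\langle t\rangle^{-2},\qquad\|Z-\Ul\|\lesssim1,\label{b1}\\
|\partial_tZ|\lesssim\fm,\qquad|\nabla^jZ|\lesssim\langle t\rangle^j\fm,\label{b2}\\
\|Z_u\cdot\nabla Z\|\lesssim\langle t\rangle^2 .\label{b3}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{stat}, $(\partial_s-\mathcal L)\mathcal K=\check\varphi(s)\Pi(F,0)$, where $\check\varphi$ is the inverse Fourier transform of $\varphi$. Hence $V$ solves the linear equation with time factor $\int_{-\infty}^te^{i\lambda(t-s)}\check\varphi(s)\,ds=e^{i\lambda t}+O(\langle t\rangle^{-\infty})$. Since $e^{t\mathcal L}$ is unitary, \eqref{b1} follows.

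For $p\in S^r$ with $r\ge0$ we have
\[
|\mathcal J_l[p]|\lesssim\langle t\rangle^{r+1}\langle t\omega_l\rangle^{-1}.
\]
This is clear if $|t\omega_l|\le1$. Otherwise we split the integral at $s=|\omega_l|^{-1}$ and integrate by parts in the second piece, once if $r>0$ and twice if $r=0$. We also have
\begin{equation}\label{grad}
\nabla\mathcal J_l[p]=i\nabla\mu_l\,\mathcal J_l[sp]+\mathcal J_l[\nabla p],\qquad\nabla p\in S^{r+1/4},
\end{equation}
and $|\omega_l|\gtrsim\dist(x,\Gamma)$ on $\supp\chi_l$. This proves \eqref{b2}.

For \eqref{b3} we expand using \eqref{Vdec}; complex conjugation does not affect the estimates. Terms containing $R$ are $O(\langle t\rangle\fm)$. Distinct parallel chords do not interact. Two transversal chords contribute $O(\langle t\rangle^3\langle t\omega_l\rangle^{-1}\langle t\omega_{l'}\rangle^{-1})$, whose $L^2$ norm is $O(\langle t\rangle^2)$.

It remains to consider the interaction of a chord with itself. By \eqref{symbol}, the component of the velocity of $V_l$ along $\nabla\mu_l$ lies in $e^{i\lambda t}\mathcal J_l[S^{-3/4}]$, so it is $O(\langle t\rangle^{1/4})$. By \eqref{grad} the contribution is $O(\langle t\rangle^{5/4}\fm)$, whose $L^2$ norm is $O(\langle t\rangle^{7/4})$.
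\end{proof}

Near a chord $\Gamma_l$ we use positively oriented orthonormal coordinates $(z,z^\perp)$, with $\Gamma_l\subset\{z^\perp=0\}$ and $z$ increasing upwards. Then $\ee=(\lambda,\lambda')$ with $\lambda'=\pm\sqrt{1-\lambda^2}$, and we write $U$ as $(u_z,u_{z^\perp},\rho)$.

\begin{lemm}\label{profile}
The force $F$ is resonant if and only if $\alpha_l(\lambda,\cdot)\not\equiv0$ for some $l$. This holds if the circulation of $F$ around some closed ray is nonzero.

In the resonant case $\|\Ul(t)\|^2$ is comparable to $t$ for large $t$. Moreover, there is an open segment $\mathcal S\subset\Gamma_l$ such that, as $T\to\infty$,
\begin{equation}\label{lim}
T^{-1}e^{-i\lambda Ts}V(Ts,z,y/T)-A_T(s,z,y)\,(1,0,i)\to0
\end{equation}
in $C^\infty([\frac12,1]_s\times\mathcal S_z\times\RR_y)$. The function $A_T$ is smooth, entire in $y$, and $2\pi$-periodic in $\vartheta_l(\lambda)\log T$, and $\partial_yA_T(1,\cdot,\cdot)\not\equiv0$.
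\end{lemm}

\begin{proof}
Suppose all $\alpha_l(\lambda,\cdot)$ vanish. Then $\mathbf a_l\in\omega_lS^0+S^{-3/4}$, so $V=O(t^{1/4})$ and $F$ is not resonant. Also $\psi_\lambda$ is smooth. In this case the stationary equations give, along each chord,
\[
\partial_z\pi+i\lambda'u_{z^\perp}\ \text{and}\ F_z\ \text{differ by a constant multiple of}\ u_{z^\perp}=-\partial_z\psi_\lambda .
\]
Indeed $i\lambda u_z-\lambda\rho=-i\lambda'u_{z^\perp}$, by the buoyancy equation. Since $\psi_\lambda$ vanishes at both ends, the integral of $F$ along the chord is the increment of $\pi$. The circulation around every closed ray is therefore zero.

Now suppose $\alpha_l(\lambda,\cdot)\not\equiv0$. Choose $\mathcal S\Subset\Omega$ away from the other cutoffs, and put $\omega'(z)=\partial_{z^\perp}\mu_l(z,0)\ne0$. On $\mathcal S$ the vector in \eqref{symbol} is $\omega'(1,0,i)$. We have $T\omega_l(z,y/T)\to\omega'(z)y$ in $C^\infty$. For $1\le s\le T$, the difference between $\tilde\alpha_l(z,y/T,s)$ and $\tilde\alpha_l(z,0,s)$ is $O(T^{-1}\log T)$ in $C^\infty(\mathcal S\times\RR)$. Rescaling the integral in \eqref{Vdec} gives \eqref{lim} with
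\[
A_T(s,z,y)=i\omega'(z)\int_0^se^{i\omega'(z)ys'}\tilde\alpha_l(z,0,Ts')\,ds' .
\]
The $S^{-3/4}$ term and $R$ contribute $o(1)$ with all derivatives. The stated properties of $A_T$ follow from this formula and the injectivity of the Fourier transform.

Finally, $|\Re(e^{i\lambda t}A_T(1,0,i))|=|A_T|$. By periodicity in $\log T$, the $L^2$ norm of $A_T(1,\cdot,\cdot)$ on a fixed rectangle is bounded below. Hence $\|Z(T)\|^2\gtrsim T$. The upper bound follows from \eqref{b2}.
\end{proof}

\section{Stability}\label{stab}

We first cut off $Z$ near the wall. Let $\psi$ be its stream function and $\mathsf d=\dist(\cdot,\partial\Omega)$, and put $\Omega_\delta=\{\mathsf d<\delta\}$. Choose a smooth $\chi$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$, and define
\[
Z^\delta=\big(\nabla^\perp(\chi(\mathsf d/\delta)\psi),\ \chi(\mathsf d/\delta)Z_\rho\big),\qquad Z^0=Z .
\]
For a field $U'$ in the range of $\Pi$, put
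\[
\mathcal R_\nu(U')=\Pi\big(\partial_tU'+u'\cdot\nabla U'-\mathcal LU'-\nu\Delta U'-\eps(F,0)\cos\lambda t\big).
\]

\begin{lemm}\label{layer}
For $T\ge1$, $0\le t\le T$ and $0<\delta\le c/T$, with $c$ small,
\begin{gather*}
|\nabla^jZ^\delta|\lesssim(T^j+\delta^{-j}\mathbf 1_{\Omega_\delta})\fm,\qquad\|\fm\|_{L^2(\Omega_\delta)}+\|Z^\delta-Z\|\lesssim(\delta T)^{\frac12},\\
\|\mathcal R_0(\eps Z^\delta)\|\lesssim\eps\big(\langle t\rangle^{-2}+(\delta T)^{\frac12}+\eps T^2\big).
\end{gather*}
\end{lemm}

\begin{proof}
The chords are transversal to $\partial\Omega$, which gives the bound for $\fm$. The weight $\fm$ changes by a bounded factor over distances $\delta$. Since $\psi$ vanishes on $\partial\Omega$, \eqref{b2} gives
\[
|\psi|+|\partial_t\psi|\lesssim\delta\fm,\qquad|Z_u\cdot\nabla\mathsf d|\lesssim\delta T\fm\quad\text{in }\Omega_\delta .
\]
This proves the pointwise bound, and $\|Z^\delta-Z\|+\|\partial_t(Z^\delta-Z)\|\lesssim(\delta T)^{1/2}$.

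For the quadratic term, write $Z^\delta=\chi Z+\delta^{-1}\chi'\psi\,(\nabla^\perp\mathsf d,0)$. We have
\[
Z_u^\delta\cdot\nabla\mathsf d=\chi Z_u\cdot\nabla\mathsf d,\qquad Z_u^\delta\cdot\nabla\psi=-\delta^{-1}\chi'\psi\,Z_u\cdot\nabla\mathsf d .
\]
Hence $|Z_u^\delta\cdot\nabla Z^\delta|\lesssim T\fm^2$ in $\Omega_\delta$, and the $L^2(\Omega_\delta)$ norm of this is $O(T^2)$. We conclude using \eqref{b1} and \eqref{b3}.
\end{proof}

Let $U'$ be a smooth field in the range of $\Pi$, vanishing on $\partial\Omega$ if $\nu>0$. Combining the energy inequality for $U$ with its weak formulation tested against $U'$ gives the usual relative energy inequality for $w=U-U'$:
\begin{equation}\label{rel}
\begin{split}
\tfrac12\|w(t)\|^2+\nu\int_0^t\|\nabla w\|^2\le\tfrac12\|w(0)\|^2+\int_0^t\Big(&\langle G-\mathcal R_0(U'),w\rangle\\
&-\langle w_u\cdot\nabla U',w\rangle-\nu\langle\nabla U',\nabla w\rangle\Big).
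\end{split}
\end{equation}
In particular, a smooth solution is the only solution with its initial data.

\begin{proof}[Proof of Theorem \ref{t1}]
We take $U'=\eps Z^\delta$ with
\[
\delta=c\min\big\{\nu/(\eps T),\ (\nu/T)^{\frac12}\big\}\le cT^{-2}.
\]
Suppose $\nu>0$. By Lemma \ref{layer} and the Poincar\'e inequality $\|w\|_{L^2(\Omega_\delta)}\lesssim\delta\|\nabla w\|$,
\[
|\langle w_u\cdot\nabla U',w\rangle|\le C\eps T^2\|w\|^2+C\eps T\delta\|\nabla w\|^2 .
\]
For small $c$ the last term is at most $\frac\nu2\|\nabla w\|^2$. Next,
\[
\nu|\langle\nabla U',\nabla w\rangle|\le\tfrac\nu2\|\nabla w\|^2+C\nu\eps^2(T^3+T/\delta).
\]
Gronwall's inequality applied to \eqref{rel} now bounds $\sup_{[0,T]}\|w\|$ by $Ce^{C\eps T^3}$ times
\[
\|U(0)\|+\int_0^T\|G\|\,dt+\eps\Big(1+\delta^{\frac12}T^{\frac32}+\eps T^3+(\nu T^4)^{\frac12}+(\nu T^2/\delta)^{\frac12}\Big).
\]
By the choice of $\delta$ and since $\nu T^3\le1$, the last bracket is $O(1+\eps T^3+(\nu T^5)^{1/4})$. Also $\|Z^\delta-\Ul\|\lesssim1$. This proves the theorem for $\nu>0$. For $\nu=0$ we have $\delta=0$, and the same argument applies without the viscous and boundary terms.
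\end{proof}

\section{Amplitude equations}\label{amp}

In \S\ref{sub} the profile of the attractor will be $A_0+\Phi_y$, and the amplitude of the subharmonic will be $d$. These complex functions of $(\tau,z,y)$ have to solve
\begin{equation}\label{red}
\Phi_\tau=gd^2,\qquad d_\tau=g\,(A_0+\Phi_y)_y\,\bar d,
\end{equation}
where $g>0$ is a constant. The first equation describes the feedback of the subharmonic. Neglecting it would leave an error of size $|d|^2$, and this would not be enough for Theorem \ref{t2}.

\begin{prop}\label{ampl}
Suppose $A_0(z,y)$ is smooth on $\mathcal S\times\CC$ and holomorphic in $y$, with $\partial_yA_0\not\equiv0$. There is $c_1>0$ such that for every $\eta>0$ there are $M>0$ and $\Phi,d\in C_c^\infty((-M,0]\times\mathcal S\times\RR)$ satisfying $\|d(0)\|\ge c_1$ and
\[
\int_{-M}^0\Big(\big\|(\Phi_\tau-gd^2)_y\big\|+\big\|d_\tau-g(A_0+\Phi_y)_y\bar d\big\|\Big)d\tau\le\eta .
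\]
\end{prop}

\begin{proof}
\textbf{Step 1. Removing the edges.} After translating $y$, we may assume $\partial_yA_0(z_0,0)\ne0$. Multiplying $\Phi$ and $d$ by complex constants and $\tau$ by a positive constant turns \eqref{red} into
\[
\Phi_\tau=d^2,\qquad d_\tau=(S+\Phi_{yy})\bar d,\qquad S=\partial_yA_0/\partial_yA_0(z_0,0).
\]
Choose $r_0>0$ and a nonzero $\chi\in C_c^\infty(\mathcal S;[0,1])$ such that $|S-1|\le\frac1{20}$ for $z$ near $\supp\chi$ and complex $|y|\le2r_0$. Put $\varrho=r_0^2-y^2$ and $f^*(y)=\overline{f(\bar y)}$. On $|y|<r_0$, the ansatz $d=\chi\sqrt\varrho\,D$, $\Phi=\chi^2\varrho\,\Xi$ leads to
\begin{equation}\label{hol}
\Xi_\tau=D^2,\qquad D_\tau=SD^*+\chi^2(\varrho\,\Xi)_{yy}D^* .
\end{equation}
This system makes sense for functions holomorphic in $|y|<2r_0$, with $z$ as a parameter.

\noindent\textbf{Step 2. A convergent series.} We solve \eqref{hol} for $\tau\le0$ in the form
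\[
D=\sum_{j\ge0}\delta_0^{2j+1}D_j,\qquad\Xi=\sum_{j\ge1}\delta_0^{2j}\Xi_j .
\]
Let $\Sigma=\sqrt{SS^*}$ and $D_0=e^{\Sigma\tau}\sqrt{S/\Sigma}$. Then $\partial_\tau D_0=SD_0^*$ and $|D_0|\le2e^{\beta\tau}$, with $\beta=\frac9{10}$. Writing $\mathcal MD=SD^*$, we define
\begin{gather*}
\Xi_m=\int_{-\infty}^\tau\sum_{a+b=m-1}D_aD_b\,d\tau',\\
D_j=\int_{-\infty}^\tau e^{(\tau-\tau')\mathcal M}\sum_{m=1}^j\chi^2(\varrho\,\Xi_m)_{yy}D_{j-m}^*\,d\tau' .
\end{gather*}
Let $n_j$ be the supremum of $e^{-(2j+1)\beta\tau}(2r_0-|y|)^{2j}|D_j|$.

We use Nagumo's form of the Cauchy estimate: if $|f|\le(2r_0-|y|)^{-N}$, then $|f'|\le e(N+1)(2r_0-|y|)^{-N-1}$. The integration in $\Xi_m$ gains a factor $1/m$, and two derivatives lose $Cm^2$. Hence
\[
|(\varrho\,\Xi_m)_{yy}|\le Cm\,e^{2m\beta\tau}(2r_0-|y|)^{-2m}\sum_{a+b=m-1}n_an_b .
\]
In the weighted supremum norms, $e^{\tau\mathcal M}$ has norm at most $e^{1.1\tau}$ for $\tau\ge0$. Since $(2j+1)\beta-1.1\ge j$ for $j\ge1$, the second integration gains $1/j\le1/m$. Therefore
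\[
n_j\le C\sum_{a+b+c=j-1}n_an_bn_c .
\]
Comparison with the analytic solution of $\mathcal N(s)=2+Cs\,\mathcal N(s)^3$ gives $n_j\le C^{j+1}$.

We fix $\delta_0$ small. The series then converge on $|y|\le r_0$ with their $y$-derivatives, and these are $O(e^{\beta\tau})$. Also $|D|\ge\delta_0/4$ at $\tau=0$. Each term is smooth in $z$, because $z$-derivatives only produce powers of $\tau$. Replacing the series by long partial sums, we get smooth functions with the same bounds. They solve \eqref{hol} up to errors which, with their $y$-derivatives, are arbitrarily small multiples of $e^{\beta\tau}$.

\noindent\textbf{Step 3. Cutoffs.} For small $s>0$ take $\chi_1,\chi_2\in C_c^\infty((-r_0,r_0);[0,1])$ with derivatives $O(1/s)$. We require $\chi_2=1$ on $|y|\le r_0-s$ and $\chi_1=1$ near $\supp\chi_2$. Put
\[
\Phi=\chi_1\chi^2\varrho\,\Xi,\qquad d=\chi_2\chi\sqrt\varrho\,D .
\]
No new error appears in the equation for $d$. The new error in the first equation is $\partial_y\big((\chi_1-\chi_2^2)\chi^2\varrho D^2\big)$. It is supported in a set of measure $O(s)$ on which $\varrho=O(s)$, so its $L^2$ norm is $O(s^{1/2}e^{\beta\tau})$.

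Finally we cut off both functions on $-M\le\tau\le-M+1$, at a cost $O(e^{-\beta M})$. The lower bound for $\|d(0)\|$ does not depend on the truncation, on $s$ or on $M$.
\end{proof}

\section{The subharmonic wave}\label{sub}

\begin{proof}[Proof of Theorem \ref{t2}]
We construct a smooth field $U$ and then define $G=\mathcal R_\nu(U)$.

\noindent\textbf{Step 1. Parameters.} We use the chord and the coordinates of Lemma \ref{profile}. We only consider $T$ with $\vartheta_l(\lambda)\log T\in2\pi\ZZ$, so that $A_0:=A_T(1,\cdot,\cdot)$ is independent of $T$. By the intermediate value theorem there is $\zeta\in\RR$ with
\begin{equation}\label{res}
\lambda\zeta-\lambda'=\lambda r/2,\qquad r:=\sqrt{1+\zeta^2}.
\end{equation}
This says that a plane wave with wave vector $(1,\zeta)$ has frequency $\lambda/2$. Put
\[
g=\frac{\zeta+r}{4r^2}>0,\qquad g'=\frac{\zeta-r}{4r^2}.
\]
Let $c_1,M,\Phi,d$ be given by Proposition \ref{ampl}, with a tolerance $\eta_1$ to be chosen.

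Given a large $K_1$, we choose an admissible $T=K\eps^{-1/3}$ with $K_1\le K\le K_0:=K_1e^{2\pi/\vartheta_l(\lambda)}$. The amplitude, the strain and the wave number of the subharmonic are
\[
\fa=\eps T,\qquad\sigma=\eps T^2,\qquad k=\eps^{-2/3}.
\]
They satisfy
\begin{equation}\label{scales}
\fa T=\sigma,\quad k\fa=K,\quad T/k=\sigma/K,\quad1/T=\sigma/K^3,\quad\nu k^2\le\sigma/K^2 .
\end{equation}

We work with smooth functions of $(t,\tau,z,y,\theta)$ which are $2T_0$-periodic in $t$ and $2\pi$-periodic in $\theta$. Here $\tau\in[-M,0]$, and $(z,y)$ lies in a fixed compact neighborhood $Q$ of the supports of $\Phi$ and $d$. These functions are evaluated at
\[
\tau=\sigma(t-T),\qquad y=Tz^\perp,\qquad\theta=\theta(t,x),
\]
with the phase $\theta(t,x)$ defined below. Subscripts denote partial derivatives in the five variables, and $\mathsf D=\partial_t+\sigma\partial_\tau$.

Bounds for such functions are meant in $C^\infty$. The constants in $O(\cdot)$ may depend on $\Phi,d,M$, but not on $K$ or $\eps$. The symbol $o(1)$ refers to $\eps\to0$ with $K_1$ fixed. We write $\fo$ for $O(K^{-1})+o(1)$, and $\equiv$ for equality modulo $\sigma\fo$. Note that $\sigma=o(1)$, and that $\fa$, $1/T$, $T/k$ and $\nu k^2$ are all $\equiv0$.

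\noindent\textbf{Step 2. The mean flow and the phase.} Define real functions $\Psi,\Theta$ by
\[
\Psi-i\Theta=e^{i\lambda t}\Phi+\sigma\Phi_1,\qquad\Phi_1=\frac{ig'}{2\lambda}\bar d^{\,2}e^{-i\lambda t}+\frac{i\zeta}{2\lambda r^2}|d|^2,
\]
and put
\[
W=\big(\nabla^\perp(\fa\Psi/T),\ \fa\Theta_y\big)=\fa\,(\Psi_y,\,-\Psi_z/T,\,\Theta_y).
\]
Write $\overline U=\eps Z+W=\fa(a,a^\perp,\beta)$, with velocity $\bar u$. Since $t/T=1+\tau/K^3$, \eqref{lim} gives
\begin{equation}\label{mean}
a-i\beta=Ae^{i\lambda t}+\fo,\qquad A:=A_0+\Phi_y,\qquad a^\perp=o(1).
\end{equation}
Here we regard $e^{-i\lambda t}V$ as a function of $(\tau,z,y)$.

The last term of $\Phi_1$ is purely imaginary. Hence $f=a+\zeta a^\perp$ contains only the harmonics $e^{\pm i\lambda t}$, and we can define
\[
X=\partial_t^{-1}f-\sigma\partial_t^{-2}f_\tau,\qquad\theta=k(z+\zeta z^\perp)-KX,\qquad\tz=\zeta-\sigma X_y .
\]
Here and below, $\partial_t^{-1}$ and $\partial_\theta^{-1}$ denote primitives of mean zero. We have $\mathsf DX=f+O(\sigma^2)$, and by \eqref{mean}
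\begin{equation}\label{X}
\lambda X=\Im(Ae^{i\lambda t})+\fo=-\beta+\fo,\qquad\mathsf D\tz\equiv-\sigma a_y .
\end{equation}
By \eqref{scales}, $\nabla\theta=k(1-\fa X_z,\tz)$. Therefore
\[
(\partial_t+\bar u\cdot\nabla)\theta=K\big(O(\sigma^2)-\fa aX_z-\sigma a^\perp X_y\big)=\sigma o(1).
\]
It follows that for every function $H=O(1)$,
\begin{equation}\label{transp}
(\partial_t+\bar u\cdot\nabla)H\equiv\mathsf DH .
\end{equation}

\noindent\textbf{Step 3. The subharmonic.} Let
\[
E=E_0+\sigma E_1,\qquad E_0=\sqrt2\,d\,e^{i\lambda t/2}\cos\theta .
\]
The corrector $E_1=O(1)$ is chosen in Step 5. It has mean zero in $\theta$ and is supported in $\supp d$. Put
\[
v=\frac{r\Re E}{1+\tz^2},\qquad q=-\Im E,\qquad p=\partial_\theta^{-1}v,\qquad U'=(u',\rho')=\big(\nabla^\perp(\fa p/k),\ \fa q\big).
\]
By \eqref{scales}, $u'/\fa\equiv v(\tz,-1)$. In $u'\cdot\nabla\theta$ the terms containing $p_\theta$ cancel exactly, which leaves $u'\cdot\nabla\theta\equiv\sigma p_y$. Also $u'\cdot\nabla y\equiv-\sigma v$ and $u'\cdot\nabla z\equiv0$. Hence for $H=O(1)$,
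\begin{equation}\label{brack}
u'\cdot\nabla H\equiv\sigma[p,H],\qquad[p,H]:=p_yH_\theta-vH_y .
\end{equation}

We now compute the change in the residual of \eqref{bous} when $W+U'$ is added to $\eps Z$, and divide it by $\fa$. The viscous term is $O(\nu k^2)\equiv0$. The advection of $\eps Z$ by $W$ is $O(\fa)\equiv0$. By \eqref{transp} and \eqref{brack}, the momentum and buoyancy components are, modulo $\sigma\fo$,
\begin{gather}
(\mathsf D\Psi_y,0)-\Theta_y\ee+\mathsf D\big(v(\tz,-1)\big)-\sigma va_y(1,0)+\sigma[p,v](\zeta,-1)-q\ee,\label{mom}\\
\mathsf D\Theta_y+\lambda\Psi_y+\mathsf Dq-\sigma v\beta_y+\sigma[p,q]+(\lambda\tz-\lambda')v .\label{buo}
\end{gather}

Two kinds of terms in \eqref{mom} can be absorbed by the pressure. Let $H=O(1)$ be compactly supported in $(z,y)$. If $H$ is independent of $\theta$, then $(0,H_y)\equiv\nabla(H/T)$. If $H$ has mean zero in $\theta$, then $H(1,\tz)\equiv\nabla(\partial_\theta^{-1}H/k)$.

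\noindent\textbf{Step 4. The mean part of the residual.} Let $\langle\cdot\rangle$ be the mean in $\theta$. We have $\langle[p,H]\rangle=-\langle vH\rangle_y$. The second component of the mean of \eqref{mom} is thus a $y$-derivative, and we absorb it by the pressure. The first component, minus $i$ times the mean of \eqref{buo}, is
\begin{equation}\label{meanres}
\partial_y\Big((\mathsf D-i\lambda)(\Psi-i\Theta)-\sigma\big(\zeta\langle v^2\rangle-i\langle vq\rangle\big)\Big).
\end{equation}
From $v=\Re E_0/r+O(\sigma)$ and $q=-\Im E_0+O(\sigma)$ we get
\[
\zeta\langle v^2\rangle-i\langle vq\rangle=gd^2e^{i\lambda t}+g'\bar d^{\,2}e^{-i\lambda t}+\frac{\zeta}{2r^2}|d|^2+O(\sigma).
\]
The second and third terms add up to $(\partial_t-i\lambda)\Phi_1$. Hence \eqref{meanres} is
\begin{equation}\label{r1}
\equiv\sigma e^{i\lambda t}(\Phi_\tau-gd^2)_y .
\end{equation}

\noindent\textbf{Step 5. The oscillating part of the residual.} Write $H^\sim=H-\langle H\rangle$. In the oscillating part of \eqref{mom}, the component along $(1,\tz)$ is absorbed by the pressure. By \eqref{X}, the scalar product with $(\tz,-1)$ is
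\[
\equiv\mathsf D\big((1+\tz^2)v\big)-(\lambda\tz-\lambda')q+\sigma r^2[p,v]^\sim .
\]
By \eqref{res}, $\lambda\tz-\lambda'=\lambda r/2-\sigma\lambda X_y$. Dividing by $r$, we obtain
\begin{equation}\label{o1}
\mathsf D\Re E+\frac\lambda2\Big(1-\frac{2\sigma X_y}r\Big)\Im E+\sigma\Re[p,E]^\sim .
\end{equation}
In \eqref{buo} we use $\lambda\tz-\lambda'-\sigma\beta_y\equiv\lambda r/2$, which follows from \eqref{X}. Its oscillating part is
\begin{equation}\label{o2}
\equiv-\mathsf D\Im E+\frac\lambda2\Big(1+\frac{2\sigma\zeta X_y}{r^2}\Big)\Re E-\sigma\Im[p,E]^\sim .
\end{equation}
The expression \eqref{o1}, minus $i$ times \eqref{o2}, equals
\[
(\mathsf D-\tfrac{i\lambda}2)E-2i\lambda\sigma X_y(g\bar E+g'E)+\sigma[p,E]^\sim .
\]
Put $p_0=\partial_\theta^{-1}\Re E_0/r$. By \eqref{X}, this is congruent to $\sigma$ times
\[
(\partial_t-\tfrac{i\lambda}2)E_1+\partial_\tau E_0-\big(A_ye^{i\lambda t}-\bar A_ye^{-i\lambda t}\big)(g\bar E_0+g'E_0)+[p_0,E_0]^\sim ,
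\]
where the last bracket is formed with $\partial_\theta p_0$ in place of $v$.

The terms which do not involve $E_1$ have time frequencies $0$, $\pm\lambda/2$, $\pm\lambda$ and $\pm3\lambda/2$. We choose $E_1$ to cancel all those with frequency different from $\lambda/2$. What remains is
\begin{equation}\label{r2}
\sigma\sqrt2\,e^{i\lambda t/2}\cos\theta\,\big(d_\tau-gA_y\bar d\,\big).
\end{equation}

\noindent\textbf{Step 6. Size of the perturbation.} Let $\delta=T^{-5/2}$, let $\chi$ be as in \S\ref{stab}, and define
\[
U=\eps\chi(t)Z^\delta+W+U',\qquad G=\mathcal R_\nu(U).
\]
The fields $W$ and $U'$ are extended by zero. On their support $\chi(t)Z^\delta=Z$. The field $U$ is smooth and vanishes at $t=0$ and near $\partial\Omega$. It is therefore the solution of \eqref{bous} for this $G$.

By Lemma \ref{layer},
\[
\frac1{\eps T^{1/2}}\int_0^T\|\mathcal R_\nu(\eps\chi Z^\delta)\|\,dt\lesssim T^{-\frac12}(1+\eps T^3)+\delta^{\frac12}T+\nu T^3+\nu T\delta^{-\frac32}.
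\]
Since $\nu\le K^5T^{-5}$, this is $o(1)$.

For the rest of $G$ we use \eqref{r1} and \eqref{r2}. We have $dx=T^{-1}dz\,dy$, $dt=\sigma^{-1}d\tau$ and $\fa T^{-1/2}=\eps T^{1/2}$. Proposition \ref{ampl} thus gives
\[
\int_0^T\|G\|\,dt\le\eps T^{\frac12}\big(C_\lambda\eta_1+O(K^{-1})+o(1)\big),
\]
where $C_\lambda$ depends only on $\lambda$. The bracket is at most $\eta$ if we choose first $\eta_1$ small, then $K_1$ large, and then $\eps$ small.

\noindent\textbf{Step 7. Period doubling.} Shifting the time by $T_0$ changes $\tau$ by $O(\sigma)$ and $\theta$ by $O(K\sigma)$, and it changes the sign of $e^{i\lambda t/2}$. Hence, modulo $o(\eps T^{1/2})$ in $L^2$,
\[
W(T-jT_0)=W(T),\qquad U'(T-jT_0)=(-1)^jU'(T),\qquad j=1,2 .
\]
By \eqref{periodic}, \eqref{b1} and Lemma \ref{layer}, $\eps Z^\delta$ changes by $O(\eps)$. Finally,
\[
|U'|^2=\fa^2\big(|d|^2(1+\cos2\theta)+o(1)\big),
\]
and integration by parts in $z$ shows that the integral of $|d|^2\cos2\theta$ is $o(1)$. Thus $\|U'(T)\|=\eps T^{1/2}(\|d(0)\|+o(1))$, and the theorem holds with $c_0=c_1$.
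\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1). If $T_\eps=O(\eps^{-1/3})$, Theorem \ref{t1} bounds the relative error by $C(\eta^{1/2}+\eta)+o(1)$, which gives stability. Otherwise $\eps^{1/3}T_\eps\to\infty$ along a sequence. Theorem \ref{t2} and \eqref{periodic} then give, for every $\eta$, a solution whose distance from $\eps\Ul$ is at least $\frac13c_0\eps T^{1/2}$ at one of the times $T$, $T-T_0$.

(2). Replacing $V$ by $e^{i\phi}V$, we see that Theorem \ref{t1} and the lower bound in Lemma \ref{profile} hold for the forces $F\cos(\lambda t+\phi)$, uniformly in $\phi$. We apply them from an arbitrary initial time $t_0$, with $T=\eps^{-1/3}$. If $\eps$ and $\nu/\eps$ are small, this gives
\[
\|U(t_0+T)\|+C\|U(t_0)\|\ge c\,\eps T^{\frac12}=c\,\eps^{\frac56}.
\]
We square this inequality and average it over $t_0$ in an interval of length $T$.
\end{proof}

\end{document}
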